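# The rate of adaptation of a large asexual population

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the speed of evolution in the Moran model with selection and a general distribution of beneficial and deleterious mutations. The main theorem gives non-asymptotic upper and lower bounds with absolute constants. For the model of Yu, Etheridge and Cuthbertson, it shows that the net number of beneficial mutations grows at rate $(2+o(1))\gamma\log N/(\log\log N)^2$, and it identifies this rate up to a relative error $(\log N)^{-1/2+o(1)}$. The same theorem gives the speed for exponentially distributed effects, the cube-root law for small effects, the rate of Muller's ratchet in the fast regime, and the population size at which adaptation overcomes the ratchet. For fixed parameters and bounded effects, we also prove that the travelling wave is asymptotically Gaussian.

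## 1. Introduction

### 1.1 The model

There are $N\ge2$ individuals, with fitnesses $x_1,\dots,x_N\in\mathbb R$. Let $\rho>0$, and let $\Lambda$ be a finite measure on $\mathbb R\setminus\{0\}$ with mass $U>0$ and finite second moment. The transitions are as follows.

- **Mutation.** Each $x_i$ jumps by $w$ at rate $\Lambda(dw)$.
- **Resampling.** For each ordered pair $(i,j)$, $x_j$ is set equal to $x_i$ at rate $\rho/N$.
- **Selection.** For each ordered pair $(i,j)$, $x_j$ is set equal to $x_i$ at rate $(x_i-x_j)^+/N$.

Write $m$ and $V$ for the empirical mean and variance of the fitnesses, and $D=\max_i x_i-m$ for the lead of the fittest individual. The centred process has a unique stationary law $\pi$, and the *speed*
$$v=\lim_{t\to\infty}m(t)/t$$
exists and is deterministic (Lemma 5).

The model of Yu, Etheridge and Cuthbertson [YEC] is the case
$$\rho=1,\qquad \Lambda=U\big(q\delta_\gamma+(1-q)\delta_{-\gamma}\big).\tag{1}$$
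They count fitness in units of $\gamma$, so their rate of adaptation is $v/\gamma$.

### 1.2 Previous results

For (1) with fixed parameters and $q>0$, [YEC] proved that $v\ge(\log N)^{1-\delta}$ for every $\delta>0$ and large $N$. They argued heuristically that the population forms a Gaussian wave. Kelly [K1] proved $v\le C\log N/(\log\log N)^2$ with an unspecified constant. In [K2] he proved a lower bound of that order for the maximal fitness on bounded time intervals.

Sharp results were known for much slower mutation. Durrett and Mayberry [DM] treated $U=N^{-\alpha}$, and [H+] treated random effects when $NU$ is of order $1/\log N$. Schweinsberg [S] proved the speed predicted by Desai and Fisher [DF] in a close variant of (1) with $q=1$. His assumptions imply $\gamma\to0$ and $\log N=o(\log^2(\gamma/U))$, and in that regime a single fitness class typically dominates. He notes that the precise rate in the model of [YEC] is unknown, and leaves faster mutation as an open question.

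Roberts and Schweinsberg [RS] proved a Gaussian profile for a branching Brownian motion, in which particles are independent and the population size is not fixed. For Muller's ratchet ($q=0$), see [EPW] for the problem of finding the click rate, and [GSW] for rigorous rates in a variant with tournament selection.

Non-rigorous travelling-wave theory predicts the speed in many more regimes [TLK, RWC, RBW, DF, G+, Go+, F]. It treats the bulk of the population deterministically and matches it to a stochastic edge.

### 1.3 New results

Let $\psi(\theta)=\int(e^{\theta w}-1)\Lambda(dw)$. For $\theta>0$ with $\psi''(\theta)=\int w^2e^{\theta w}\Lambda(dw)<\infty$, define
$$I(\theta)=\frac12\int_0^\theta \alpha^2\psi''(\alpha)\,d\alpha,\qquad L(\theta)=\log^+\frac{N}{1+\rho\theta}.$$
The main theorem makes precise the rule
$$v\approx\psi'(T),\qquad\text{where } I(T)=L(T).$$
The errors are measured by
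$$Q(\theta)=2+\log N+\theta\int(1+\theta^2w^2)(1+e^{\theta w})\Lambda(dw),\qquad \mathcal E(\theta)=\sqrt{\theta^3\psi''(\theta)}+\log Q(\theta).$$

**Theorem 1.** *There is an absolute constant $C$ such that the following hold for all $N,\rho,\Lambda$ and all $\theta>0$ with $\psi''(\theta)<\infty$.*

*(a)* $v\le\psi'(\theta)+2\theta^{-2}\big(\log N-I(\theta)\big)$.

*(b)* $v\le\psi'(\theta)+2\theta^{-2}\big(L(\theta)-I(\theta)+C\log Q(\theta)\big)$.

*(c) If $I(\theta)+C\mathcal E(\theta)\le L(\theta)$, then* $v\ge\psi'(\theta)-C\theta^{-2}\mathcal E(\theta)$.

The first corollary settles the problem studied in [YEC, K1, K2].

**Corollary 2.** *Fix $\rho$ and $\Lambda$, and let $N\to\infty$.*

*(i) Suppose $\gamma:=\sup\operatorname{supp}\Lambda\in(0,\infty)$, and define $T$ by $I(T)=\log N$. Then*
$$0\le\psi'(T)-v=O\left(\frac{(\log N)^{1/2}}{(\log\log N)^{3/2}}\right),\qquad v\sim\frac{2\gamma^2\log N}{(\log\log N)^2}.$$

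*(ii) Suppose that on $(0,\infty)$ the measure $\Lambda$ has density $cw^{k-1}e^{-w/\gamma}$ with $c,k,\gamma>0$. Then $v\sim2\gamma^2\log N$.*

Since the constant in Theorem 1 is absolute, the parameters may depend on $N$. This includes weak selection, such as $\gamma=N^{-\alpha}$ with $\alpha<1$.

**Corollary 3.** *Consider (1) with $q\in[0,1]$ fixed, $\gamma=\gamma_N\le1$ and $U=U_N$. Suppose that $\ell:=\log(N\gamma)\to\infty$, that $\log\log N+|\log(U/\gamma)|=o(\ell)$, and that $U/(\gamma\ell)\to\kappa\in[0,\infty]$. Put*
$$j(z)=\frac12\int_0^z r^2\big(qe^r+(1-q)e^{-r}\big)dr.$$

*(i) If $\kappa=0$ and $q>0$, then $v\sim2\gamma^2\ell/\log^2(\gamma\ell/U)$.*

*(ii) If $0<\kappa<\infty$, then $v/(U\gamma)\to qe^z-(1-q)e^{-z}$, where $j(z)=1/\kappa$. When $q=0$ and $\kappa\le1$ there is no such $z$, and the limit is $0$.*

*(iii) If $\kappa=\infty$, then $v-(2q-1)U\gamma\sim(6U^2\gamma^4\ell)^{1/3}$.*

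Part (i) is the leading-order speed predicted in [DF, RBW]. Part (iii) is the cube-root law of the diffusive theory begun in [TLK]. Part (ii) contains two predictions about the ratchet [RWC, RBW, Go+].

- If $q=0$ and $\kappa>1$, the ratchet clicks at rate $(e^{-z}+o(1))U$, where $e^{-z}(1+z+z^2/2)=1-1/\kappa$.
- If $0<q<1/2$, the population adapts for large $N$ when
$$\lim\frac{\gamma\log(N\gamma)}U>1-2q-\sqrt{q(1-q)}\,\log\frac{1-q}q,$$
and declines when the reverse strict inequality holds. The right side is the value of $j$ at the zero of $qe^z-(1-q)e^{-z}$.

The last result gives the shape of the wave.

**Theorem 4.** *Fix $\rho$ and a measure $\Lambda$ of bounded support, with $\gamma=\sup\operatorname{supp}\Lambda>0$. Under $\pi$, as $N\to\infty$,*
$$\frac1N\sum_{i=1}^N\delta_{(x_i-m)/\sqrt v}\ \longrightarrow\ \mathcal N(0,1)$$
*weakly, in probability. Moreover $E_\pi D\sim2\gamma\log N/\log\log N$.*

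We do not claim that the error terms are optimal. Theorem 1 does not give the sharp speed for the slow mutation rates of [DM, H+], or for beneficial effects with no exponential moment.

### 1.4 Method

The upper bound comes from an exact identity for the entropy of the weights $p_i\propto e^{\theta x_i}$. The linear equation for the cumulant generating function of an infinite population is classical [B], and the use of nonnegative entropy recalls the random energy model [D]. The new observation is that the finite-population correction to that equation is monotone in $\theta$.

For the lower bound, we show that a parabola of too small a curvature can rarely touch $t\mapsto\int_0^tm$ from above. We then measure the set of slopes of touching parabolas, an idea borrowed from the Alexandrov–Bakelman–Pucci estimate. The mean fitness is removed by an exponential factor, as in the martingales of [S].

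## 2. Preliminaries

Let $\mathcal L$ be the generator, and let $W=\max_i x_i-\min_ix_i$. For any numbers $f_1,\dots,f_N$, symmetrising in $i,j$ gives
$$\frac1N\sum_{i,j}\big(\rho+(x_i-x_j)^+\big)(f_i-f_j)=\frac1N\sum_{i,j}(x_i-x_j)^+(f_i-f_j)=\sum_i(x_i-m)f_i.\tag{2}$$

**Lemma 5.** *The centred process has a unique stationary law $\pi$, and $E_\pi W^2<\infty$. From every initial state, $m(t)/t$ converges almost surely and in $L^1$ to*
$$v=\psi'(0)+E_\pi V,\qquad\text{where }\psi'(0)=\int w\,\Lambda(dw).\tag{3}$$
*If $\Gamma:\mathbb R^N\to\mathbb R$ is Lipschitz and $\Gamma(x+c\mathbf 1)=\Gamma(x)+\beta c$ for all $c$, then $E_\pi\mathcal L\Gamma=\beta v$.*

*Proof.* Let $\Sigma_t$ be the sum of the absolute sizes of all mutations up to time $t$. It is a square-integrable compound Poisson process. Both $W_t$ and $|m(t)-m(0)|$ are at most $W_0+\Sigma_t$. In particular there is no explosion.

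With probability $e^{-NU}$ there is no mutation during $[0,1]$. Without mutations, the number of fittest individuals increases at rate at least $\rho/2$ and decreases at rate at most $\rho N$, until it reaches $0$ or $N$. Hence $P(W_1=0)\ge p$ for some $p>0$ independent of the initial state. This is Doeblin's condition, so $\pi$ exists, is unique and ergodic, and charges $\{W=0\}$. Iterating
$$\|W_1\|_2\le\sqrt{1-p}\,\|W_0\|_2+\|\Sigma_1\|_2$$
gives $E_\pi W^2<\infty$.

For Lipschitz $\Gamma$, the sum of the absolute jump sizes weighted by their rates is $O(1+W^2)$. So Dynkin's formula applies under $\pi$. By (2), $\mathcal Lm=\psi'(0)+V$, and the ergodic theorem gives almost sure convergence to (3) under $\pi$. This extends to every initial state, since $\{W=0\}$ is hit almost surely. The bound by $W_0+\Sigma_t$ gives uniform integrability. Finally, $\Gamma-\beta m$ is an integrable function of the centred state, so its mean drift under $\pi$ is zero. ∎

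**Scaling.** The process $\theta x(\theta t)$ is of the same type. It has resampling parameter $\theta\rho$, exponent $\alpha\mapsto\theta\psi(\theta\alpha)$ and speed $\theta^2v$. Its values of $I,L,Q,\mathcal E$ at $1$ are the original values at $\theta$. It therefore suffices to prove Theorem 1 for $\theta=1$. In that case we write $I,L,Q$ without arguments, and
$$2+\log N,\quad U,\quad \int|w|\,\Lambda(dw),\quad I,\quad \sup_{[0,1]}\max(|\psi|,|\psi'|,\psi'')\quad\text{are all at most }Q.\tag{4}$$

## 3. The upper bounds

### 3.1 An entropy identity

For $\theta\ge0$ define
$$F(\theta)=\log\sum_ie^{\theta x_i},\qquad p_i=e^{\theta x_i-F(\theta)},\qquad H(\theta)=-\sum_ip_i\log p_i=F(\theta)-\theta F'(\theta).$$
A mutation of size $w$ at $i$ changes $F$ by $\log(1+p_i(e^{\theta w}-1))$. Replacing $x_j$ by $x_i$ changes it by $\log(1+p_i-p_j)$. Put $h(z)=z-\log(1+z)\ge0$. By (2),
$$\mathcal LF(\theta)=\psi(\theta)+F'(\theta)-m-R(\theta),\tag{5}$$
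where $R=R_{\rm mut}+R_{\rm res}+R_{\rm sel}$ and
$$R_{\rm mut}=\sum_i\int h\big(p_i(e^{\theta w}-1)\big)\Lambda(dw),$$
$$R_{\rm res}=\frac\rho N\sum_{i,j}h(p_i-p_j),\qquad R_{\rm sel}=\frac1N\sum_{i,j}(x_i-x_j)^+h(p_i-p_j).$$

**Lemma 6.** *For every configuration, $R_{\rm mut}$, $R_{\rm res}$ and $R_{\rm sel}$ are nondecreasing in $\theta\ge0$.*

*Proof.* For a differentiable function $G(p)$,
$$\frac d{d\theta}G(p)=\frac12\sum_{k,l}p_kp_l(x_k-x_l)(\partial_kG-\partial_lG).$$
This is nonnegative if the numbers $\partial_kG$ are ordered in the same way as the $x_k$. The $p_k$ are so ordered, and $h'$ is increasing with $h'(0)=0$. Hence, for each $j$, both
$$h'(p_k-p_j)-h'(p_j-p_k)\quad\text{and}\quad(x_k-x_j)^+h'(p_k-p_j)-(x_j-x_k)^+h'(p_j-p_k)$$
are ordered like the $x_k$. Summing over $j$ proves the claim for $R_{\rm res}$ and $R_{\rm sel}$.

For $R_{\rm mut}$, fix $w$ and put $z=e^{\theta w}-1$. The derivative of $\sum_ih(p_iz)$ in $p_k$ is $zh'(p_kz)$, which is nondecreasing in $p_k$. The dependence on $\theta$ through $z$ contributes $we^{\theta w}\sum_ip_ih'(p_iz)$. This is nonnegative because $z$ has the sign of $w$. ∎

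Let $r(\theta)=E_\pi R(\theta)$. Lemma 5 and (5) give
$$\alpha v=\psi(\alpha)+E_\pi[F'(\alpha)-m]-r(\alpha),\qquad0\le\alpha\le\theta.\tag{6}$$
Multiply (6) at $\alpha=\theta$ by $\theta$, and subtract the integral of (6) over $[0,\theta]$. We have $F(0)=\log N$ and $\theta\psi(\theta)-\int_0^\theta\psi=\frac12\theta^2\psi'(\theta)-I(\theta)$. Therefore
$$\frac{\theta^2}2\big(v-\psi'(\theta)\big)=\log N-I(\theta)-E_\pi\left[H(\theta)+\int_0^\theta\big(R(\theta)-R(\alpha)\big)d\alpha\right].\tag{7}$$
The bracket is nonnegative by Lemma 6. **This proves Theorem 1(a).**

### 3.2 Proof of Theorem 1(b)

Take $\theta=1$. We first need a crude bound on the lead.

**Lemma 7.** $E_\pi D\le10Q^3$.

*Proof.* Define $a_1=0$ and $(1+\rho)a_{k+1}=\rho a_k+1/k$. With $\eta=\rho/(1+\rho)$, for $k<N$,
$$ka_{k+1}=(1-\eta)\sum_{i=1}^k\eta^{k-i}\Big(1+\frac{k-i}i\Big)\le1+\sum_{i=1}^k\frac1i\le Q,$$
since $(1-\eta)n\eta^n\le1$. Thus $0\le a_k\le2Q/k$ and $\sum_{k\le N}a_k\le2Q^2$.

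Let $\Gamma=\sum_ka_kx_{(k)}$, where $x_{(1)}\ge\dots\ge x_{(N)}$ are the ordered fitnesses, and let $n(z)=\#\{i:x_i>z\}$. In any transition, the change in $\Gamma$ is the integral over $z$ of the change in $a_1+\dots+a_{n(z)}$.

Suppose $n(z)=k$ with $1\le k<N$. Resampling moves $n(z)$ up and down by one, each at rate $\rho k(N-k)/N$. Selection only moves it up. Its rate is $k(N-k)/N$ times the difference between the mean fitnesses of the groups $\{x_i>z\}$ and $\{x_i\le z\}$. Both $z$ and $m$ lie between these two means, so the difference is at least $|z-m|$. Resampling and selection at level $z$ therefore contribute at least
$$\frac{k(N-k)}N\Big[(\rho+|z-m|)a_{k+1}-\rho a_k\Big]\ge\frac{N-k}N-Q\mathbf 1_{\{|z-m|<1\}}.$$
The integral over these levels is at least $D-2Q$.

Beneficial mutations do not lower $\Gamma$. A mutation of size $w<0$ at rank $k$ lowers it by at most $|w|\max_{i\ge k}a_i\le2Q|w|/k$. Hence $\mathcal L\Gamma\ge D-2Q-2Q^3$. Part (a) gives $v\le3Q$, so $E_\pi\mathcal L\Gamma\le6Q^3$ by Lemma 5. ∎

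For $N<4$, part (b) follows from (a), so let $N\ge4$. We have
$$R_{\rm res}=-\frac\rho{2N}\sum_{i,j}\log\big(1-(p_i-p_j)^2\big),\qquad\frac1{2N}\sum_{i,j}(p_i-p_j)^2=\sum_ip_i^2-\frac1N.$$
By Jensen's inequality, $R_{\rm res}(1)\ge\rho(e^{-H(1)}-1/N)$. For $\alpha\le1/(1+D)$, every $p_i(\alpha)$ is at most $e/N$. Since $-\log(1-z)\le2z$ on $[0,1/2]$, this gives $R_{\rm res}(\alpha)\le4\rho/N$.

Put $\omega=Ne^{-H(1)}$ and $\beta=\rho/(N(1+D))$. By Lemma 6,
$$\log N-H(1)-\int_0^1\big(R(1)-R(\alpha)\big)d\alpha\le\log\omega-\beta(\omega-5)^+\le\log(5+1/\beta).$$
The left side is also at most $\log N$. By Jensen's inequality and Lemma 7, its expectation is at most
$$\min\big\{\log N,\ \log(5+11Q^3N/\rho)\big\}\le L+C\log Q.$$
Substituting in (7) proves (b). ∎

## 4. The lower bound

Take $\theta=1$. We will choose a large absolute constant $A$, and then a large absolute constant $Q_0$. Increase $Q$ to the smallest integer that is at least $\max(Q,Q_0)$. This preserves (4) and changes $\log Q$ by a bounded factor. In this section, $C$ denotes absolute constants independent of $A$ and $Q_0$. Put
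$$\sigma=1+\sqrt{2\psi''(1)},\quad u=\psi'(1)-\sigma,\quad b=u-\psi(1)-1,\quad\tau=Q^2,\quad\varepsilon=e^{-I}Q^{-A}.$$
Then $\sigma,|u|,|b|\le CQ$. To prove Theorem 1(c), it suffices to show that
$$\log\frac N{1+\rho}\ge I+22\sigma+2A\log Q\tag{8}$$
implies $v\ge u-1$. We assume (8) throughout the section.

### 4.1 A linear description

Fix real numbers $c$ and $a$. Let $y_i(t)=x_i(t)-ut-c$, with mean $\bar y(t)$, and define
$$Y_t=\exp\Big(\int_0^t\bar y(r)\,dr-a\Big),\qquad\mu_t=\frac{Y_t}N\sum_i\delta_{y_i(t)}.$$
By (2), for a bounded $C^1$ function $f(t,y)$, the process $\mu_t(f(t,\cdot))$ is a local martingale plus the time integral of $\mu_t(\mathcal Gf)$. Here
$$\mathcal Gf=\partial_tf-u\,\partial_yf+Jf+yf,\qquad Jf(y)=\int\big(f(y+w)-f(y)\big)\Lambda(dw).$$

The key estimate says that the total mass $Y$ is unlikely to be nearly maximal in the middle of a long time window.

**Proposition 8.** *For any initial state, any $c,a\in\mathbb R$ and any $s\in[\tau,\tau+1]$, the event*
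$$\mathcal B=\big\{Y_s\ge e^{-1}\big\}\cap\big\{Y_t\le e\text{ and }|\bar y(t)|\le Q^8\text{ for all }t\le3\tau\big\}$$
*has probability at most $Q^{-45}$.*

The proof is a dichotomy. If the mass above $b$ ever exceeds $5\varepsilon$, it goes on to violate $Y\le e$. If it never does, it cannot sustain $Y_s\ge e^{-1}$. The first alternative uses the following test function.

**Lemma 9.** *There is a $C^1$ function $f\ge0$ on $[0,\tau]\times\mathbb R$, nondecreasing in $y$, such that*
$$f(0,y)\ge\tfrac15\ \text{ for }y\ge b,\qquad f\le e^{22\sigma},\qquad f(\tau,\cdot)\le e^{-\tau},\tag{9}$$
$$(1+|y|)f(t,y)+\int|f(t,y+w)-f(t,y)|\,\Lambda(dw)\le Q^C\,\mathcal Gf(t,y).\tag{10}$$

*Proof.* Let
$$\phi(t,z)=(1+t-z^2/\sigma^2)^+,\qquad k(t,z)=e^z\phi(t,z),\qquad B(t)=3\sigma t-\sigma t^2/4.$$
Define
$$f(t,y)=e^{B(t)}\int_{-\infty}^{y-b-\sigma t}k(t,z)\,dz,\qquad\hat f(t,y)=e^{B(t)}\int_{-\infty}^{y-b-\sigma t}e^z\mathbf 1_{\{\phi(t,z)>0\}}\,dz.$$
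For $y\ge b$ we have $f(0,y)\ge\int_{-1}^0e^z(1-z^2)\,dz\ge1/5$. Also
$$f(t,y)\le e^{B(t)}(1+t)e^{\sigma\sqrt{1+t}}\le\exp\big(\sigma(1+9t/2-t^2/4)\big).$$
This proves (9), since $\tau\ge23$.

For $|z|\ne\sigma\sqrt{1+t}$, direct calculation gives
$$(\partial_t-\psi'(1)\partial_z+J)k=(\psi(1)-\psi'(1))k+e^z\Big[\partial_t\phi+\int\big(\phi(z+w)-\phi(z)-w\,\partial_z\phi(z)\big)e^w\Lambda(dw)\Big].$$
Where $\phi=0$, the bracket is nonnegative. Where $\phi>0$, it is at least $1-\psi''(1)/\sigma^2\ge1/2$. Integrate in $z$, and use $u+\sigma=\psi'(1)$ and $\psi(1)-\psi'(1)=-b-1-\sigma$. The result is
$$\mathcal Gf\ge\tfrac12\hat f+(y-y_0(t))f,\qquad y_0(t)=b+1-2\sigma+\sigma t/2.$$
On the support of $f$ we have $y\ge b+\sigma t-\sigma\sqrt{1+t}\ge y_0(t)$. So both terms on the right are nonnegative.

Now $k$, $|\partial_tk|$ and $|\partial_zk|$ are at most $Q^Ce^z\mathbf 1_{\{\phi>0\}}$ almost everywhere. Hence
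$$f+|\partial_tf|+|\partial_yf|\le Q^C\hat f\le 2Q^C\mathcal Gf.$$
Next, $|y|f\le(y-y_0)f+|y_0|f\le Q^C\mathcal Gf$. The definition of $\mathcal G$ then gives $Jf\le Q^C\mathcal Gf$. The integral in (10) is at most $Jf+2Uf$, so (10) follows. ∎

*Proof of Proposition 8.* We may assume $Y_0\le e$. Let $S=\inf\{t:\mu_t(f(0,\cdot))\ge\varepsilon\}$.

**The case $S\le s$.** Let $\zeta=\inf\{t:Y_t>e\text{ or }|\bar y(t)|>Q^8\}$. On $\{S\le s,\ S<\zeta\}$, consider
$$Z_t=\mu_{S+t}(f(t,\cdot)),\qquad 0\le t\le\tau\wedge(\zeta-S).$$
It starts from $Z_0\ge\varepsilon$ and has drift $\mu(\mathcal Gf)\ge0$. Its jumps have size at most $e^{1+22\sigma}/N$.

Since $f$ is nondecreasing in $y$, the jumps caused by selection are nonnegative and are summed by (2). So the sum of all absolute jump sizes, weighted by their rates, is at most
$$\mu\Big(\int|f(\cdot+w)-f|\,\Lambda(dw)+2\rho f+(y-\bar y)f\Big)\le Q^C(1+\rho)\,\mu(\mathcal Gf).$$
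Take $\lambda=Ne^{-22\sigma}Q^{-C'}/(1+\rho)$, with $C'$ a large absolute constant. Since $e^{-z}-1+z\le z^2$ for $|z|\le1$, the last two bounds show that the stopped process $e^{-\lambda Z_t}$ is a supermartingale.

On $\mathcal B\cap\{S\le s\}$ we have $\zeta>S+\tau$, and (9) gives $Z_\tau\le e^{1-\tau}\le\varepsilon/2$. By (8),
$$P(\mathcal B,\ S\le s)\le e^{-\lambda\varepsilon/2}\le\exp(-Q^{A-C'}/2)\le Q^{-46}.$$

**The case $S>s$.** For $t\le s$, put $\alpha=\min(1,s-t)$ and
$$g_0(t,y)=\exp\Big(\alpha y+\int_0^\alpha(\psi(r)-ur)\,dr-(s-t-1)^+\Big).$$
Then $\mathcal Gg_0=(y-b)g_0$ for $t<s-1$, and $\mathcal Gg_0=0$ for $t>s-1$. By convexity of $\psi$,
$$\alpha b+\int_0^\alpha(\psi(r)-ur)\,dr\le\int_0^1\big[\psi(r)-\psi(1)+\psi'(1)(1-r)\big]dr=I.$$

Fix a $C^1$ function $\chi$ with values in $[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $g=\chi(y-b)g_0$. Then $g\le e^{I+1}$ and $g(0,\cdot)\le e^{I+2-\tau}$. For $y\le b$ we have $\mathcal Gg\le\mathcal Gg_0\le0$, because $g\le g_0$ with equality on that half-line. For $y>b$ we have $\mathcal Gg\le Q^Ce^I$.

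Before time $S$, (9) gives $\mu_t[b,\infty)\le5\varepsilon$. Optional stopping and Fatou's lemma therefore yield
$$E\,\mu_{s\wedge S}\big(g(s\wedge S,\cdot)\big)\le e^{I+3-\tau}+5\varepsilon sQ^Ce^I\le Q^{-47}.$$
Here we used $I\le Q$ and $\tau=Q^2$, and took $A$ large. On $\mathcal B\cap\{S>s\}$ we have $\mu_s(g(s,\cdot))\ge e^{-1}-5\varepsilon\ge1/4$. Markov's inequality gives $P(\mathcal B,\ S>s)\le Q^{-46}$. ∎

### 4.2 Proof of Theorem 1(c)

Start the centred process from $\pi$, and put $\tilde m(t)=m(t)-ut$. Suppose $d:=u-v>0$. We show that $d\le1$.

**Oscillations of the mean.** By (3), $E_\pi V\le2Q$. Write
$$\tilde m(t)-\tilde m(0)=(\psi'(0)-u)t+m^{\rm sel}_t+M_t,$$
where $m^{\rm sel}_t$ is the sum of the jumps of $m$ caused by selection. This sum is nondecreasing and has mean $tE_\pi V$. The process $M$ is a martingale with
$$EM_t^2=t\,\frac{\psi''(0)+2\rho E_\pi V}N\le5Qt,$$
since (8) implies $\rho\le N$. Let $\Omega_k=\sup_{k\le t\le t'\le k+1}(\tilde m(t)-\tilde m(t'))$. Doob's inequality gives
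$$\|\Omega_k\|_2\le CQ,\qquad E\sup_{t\le3\tau}|\tilde m(t)-\tilde m(0)|\le CQ^3.\tag{11}$$

**Touching parabolas.** Almost surely $\tilde m(t)/t\to-d<0$. So for every $c\in\mathbb R$, the function $t\mapsto\int_0^t(\tilde m-c)$ has a smallest maximiser $s(c)\in[0,\infty)$. The map $s(\cdot)$ is nonincreasing and vanishes for large $c$. It tends to infinity as $c\to-\infty$. When $s(c)>0$,
$$\tilde m(s(c)-)\ge c\ge\tilde m(s(c)).\tag{12}$$
In particular $c/s(c)\to-d$ as $c\to-\infty$.

Let $l_k$ be the length of the interval $\{c:s(c)\in(k,k+1]\}$. These facts give
$$\frac1n\sum_{k<n}l_k\to d\quad\text{almost surely},\qquad l_k\le\Omega_k.\tag{13}$$

**Touching is rare.** Fix an integer $k\ge\tau$. Move the origin of time to $k-\tau$, and the origin of fitness so that $m(0)=0$. By (11), outside an event of probability $CQ^{-4}$ we have $|\tilde m|\le Q^7$ on $[0,3\tau]$.

Suppose that this bound holds and that $l_k>0$. Then there are $s^*\in(\tau,\tau+1]$ and $c^*$ such that
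$$\int_0^t(\tilde m-c^*)\le a^*:=\int_0^{s^*}(\tilde m-c^*)\qquad\text{for all }t\le3\tau.$$
By (12), $|c^*|\le Q^7$, and hence $|a^*|\le Q^{10}$.

Round $(s^*,c^*,a^*)$ to a nearest point $(s,c,a)$ of $Q^{-8}\mathbb Z^3$. For this triple and all $t\le3\tau$,
$$\log Y_t\le(3\tau+1)Q^{-8},\qquad\log Y_s\ge-2Q^{-1}-(3\tau+1)Q^{-8},\qquad|\bar y(t)|\le Q^8.$$
So the event $\mathcal B$ of Proposition 8 occurs for this triple. There are at most $CQ^{8+15+18}=CQ^{41}$ possible triples. A union bound gives $P(l_k>0)\le CQ^{-4}$.

By (11), (13) and the Cauchy–Schwarz inequality, $El_k\le C/Q\le1$ for all $k\ge\tau$. Fatou's lemma in (13) gives $d\le1$. ∎

## 5. Proofs of the corollaries

**Corollary 2.** Write $\ell=\log N$.

(i) As $\theta\to\infty$, the normalised measure $e^{\theta w}\Lambda(dw)$ concentrates at $\gamma$, and $\psi'/\psi$ and $\psi''/\psi'$ both tend to $\gamma$. Hence $\log\psi'(\theta)\sim\gamma\theta$. By l'Hôpital's rule, $I(\theta)\sim\theta^2\psi'(\theta)/2$. Therefore
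$$T\sim\gamma^{-1}\log\ell,\qquad\psi'(T)\sim2\ell/T^2.$$
Theorem 1(a) gives $v\le\psi'(T)$.

On $[T-1,T]$ we have $\mathcal E=O(\sqrt{T\ell})$ and $L=\ell-O(\log T)$. Also $I(T-1)\sim e^{-\gamma}\ell$. So for a large constant $C'$, Theorem 1(c) applies at the point $\theta\in[T-1,T]$ with $I(\theta)=\ell-C'\sqrt{T\ell}$. Since
$$\psi'(T)-\psi'(\theta)\le2\theta^{-2}\big(I(T)-I(\theta)\big),$$
we obtain $\psi'(T)-v=O(\ell^{1/2}T^{-3/2})$.

(ii) As $\delta=1/\gamma-\theta\downarrow0$, we have $\psi'\asymp\delta^{-k-1}$, $\psi''\asymp\delta^{-k-2}$ and $I\sim\psi'/(2\gamma^2)$. In particular $\sqrt{\psi''}=o(I)$. Apply (a) with $I(\theta)=\ell$, and (c) with $I(\theta)=\beta\ell$ for fixed $\beta<1$. Then let $\beta\uparrow1$. ∎

**Corollary 3.** With $z=\gamma\theta$ we have
$$I(\theta)=(U/\gamma)j(z),\qquad\psi'(\theta)=U\gamma\big(qe^z-(1-q)e^{-z}\big).$$
Leave aside for now the case $q=0$, $\kappa\le1$. For fixed $\beta\in(0,1]$, choose $\theta$ with $I(\theta)=\beta\ell$.

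- In case (i), $z\sim\log(\gamma\ell/U)\to\infty$ and $\psi'(\theta)\sim2\beta\ell/\theta^2$.
- In case (ii), $z\to j^{-1}(\beta/\kappa)$.
- In case (iii), $z\sim(6\beta\gamma\ell/U)^{1/3}\to0$ and $\psi'(\theta)-\psi'(0)\sim U\gamma z$.

In each case $z+|\log z|=o(\ell)$ and $\theta^3\psi''(\theta)=O((1+z)\ell)$. Thus $L(\theta)=\ell-\log(\gamma+z)\sim\ell$ and $\mathcal E(\theta)=o(\ell)$.

Apply (b) with $\beta=1$ and (c) with $\beta<1$. The errors are $o(\ell/\theta^2)$, while $\psi'(\theta)-\psi'(0)\ge2\beta\ell/\theta^2$. Letting $\beta\uparrow1$ gives the claims.

If $q=0$ and $0<\kappa\le1$, then $j<1$, so (c) applies for every fixed $z$. It gives $\liminf v/(U\gamma)\ge-e^{-z}$. Also $v\le0$, because the maximal fitness cannot increase. Let $z\to\infty$. ∎

## 6. The Gaussian wave

We prove Theorem 4. Let $\ell=\log N$ and $I(T)=\ell$, and run the stationary process. By Section 5,
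$$T=O(\log\ell),\qquad v\sim2\ell/T^2,\qquad\psi''=\ell^{1+o(1)}\ \text{uniformly on }[T-1,T].$$

**Step 1: the correction $r$ is small.** By (7) and Corollary 2,
$$E_\pi H(T)+\int_0^T\big(r(T)-r(\alpha)\big)d\alpha\le\ell^{1/2+o(1)}.\tag{14}$$
At any $\alpha\ge0$,
$$R_{\rm mut}\le\psi(\alpha)-\alpha\psi'(0),\qquad R_{\rm sel}\le\tfrac12(F'-m),\qquad R_{\rm res}\le\rho\alpha(F'-m).$$
The first bound follows from $h(p_iz)\le p_ih(z)$. The second follows from (2) and $h(z)\le z/2$ on $[0,1]$. The third follows from $\log(1+p_i-p_j)\ge\alpha p_j(x_i-x_j)$, which is concavity of the logarithm.

Take $\alpha=\ell^{-1/4}$, so that $\rho\alpha\le1/4$ for large $N$. Then (6) gives
$$r(\alpha)\le\psi(\alpha)-\alpha\psi'(0)+\tfrac34\big(r(\alpha)+\alpha v-\psi(\alpha)\big),$$
whence $r(\alpha)=O(\ell^{3/4})$. By (14) and monotonicity, $\alpha(r(T)-r(\alpha))\le\ell^{1/2+o(1)}$. Thus
$$r(T)\le\ell^{3/4+o(1)}.\tag{15}$$

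We have $F'(T)\le\max_ix_i\le F(T)/T=F'(T)+H(T)/T$. So (6), (14) and (15) give
$$E_\pi D=Tv-\psi(T)+O(\ell^{0.8})\sim2\ell/T.$$
This is the assertion about the lead.

**Step 2: exponential martingales.** For $0\le t\le s\le T$ and $\xi\in\mathbb R$, define
$$Z_t(s,\xi)=\frac1N\sum_j\exp\Big((s-t+\mathrm i\xi)x_j(t)+\int_0^tm+\int_0^{s-t}\psi(\alpha+\mathrm i\xi)\,d\alpha\Big).$$
By (2), this is a local martingale in $t$. With $\Psi(\theta)=\int_0^\theta\psi$, put
$$P_t(s)=\log Z_t(s,0)=F_t(s-t)-\ell+\int_0^tm+\Psi(s-t).$$
By (5), its drift is $-R_t(s-t)$. Its martingale part is a true martingale, since $E_\pi W^2<\infty$.

For every stopping time $\eta\le s$, we therefore have $E[P_0-P_\eta]\le Tr(T)$ and $Ee^{P_\eta-P_0}\le1$. Hence $E|P_\eta-P_0|\le Tr(T)+2$. Stop when $|P_t-P_0|$ first reaches $\ell^{0.8}$ and use (15). For any deterministic $s\le T$, this shows that
$$\sup_{t\le s}|P_t(s)-P_0(s)|\le\ell^{0.8}\quad\text{with probability tending to }1.\tag{16}$$

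**Step 3: no individual carries much weight.** Put $\delta=\ell^{-0.01}$ and $s=T-2\delta$, and write
$$\Delta\varphi(z)=\varphi(z)-2\varphi(z+\delta)+\varphi(z+2\delta).$$
Apply (16) at $s$, $s+\delta$ and $s+2\delta$. The function $F_0$ is convex, and $\Psi'''=\psi''\ge0$. So with probability tending to $1$, for all $t\in[\delta,s]$,
$$\Delta F_t(s-t)\ge\Delta\Psi(s)-\Delta\Psi(s-t)-4\ell^{0.8}\ge\delta^3\min_{[T-3\delta,T]}\psi''-4\ell^{0.8}\ge\ell^{0.9}.$$
The function $\Phi_t(\alpha)=F_t(\alpha)-\alpha\max_jx_j(t)$ is nonnegative and nonincreasing. Hence $\Phi_t\ge\Delta\Phi_t=\Delta F_t$. Writing $p_j(t)$ for the weights at time $t$ with parameter $s-t$, we conclude that with probability tending to $1$,
$$\max_jp_j(t)=e^{-\Phi_t(s-t)}\le e^{-\ell^{0.9}}\qquad\text{for all }t\in[\delta,s].\tag{17}$$

**Step 4: a Gaussian factor.** Since $\operatorname{Re}\psi(\alpha+\mathrm i\xi)\le\psi(\alpha)$, the $j$th term of $Z_t(s,\xi)$ has modulus at most $p_j(t)Z_t(s,0)$.

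Consider the local martingale $Z_t(s,\xi)/Z_\delta(s,0)$ on $[\delta,s]$. Stop it when the bound in (17) fails or when $|P_t(s)-P_\delta(s)|>2\ell^{0.8}$. With probability tending to $1$ it is not stopped before $s$. Until it is stopped, its predictable quadratic variation grows at rate at most
$$e^{4\ell^{0.8}}\Big[U(1+e^{\gamma T})^2+4\rho+4D_t\Big]\sum_jp_j(t)^2.$$
For the selection term we used that $p_j\le p_i$ when $x_j\le x_i$, and that $N^{-1}\sum_j(x_i-x_j)^+\le D$.

By (17) and Step 1, the expected total quadratic variation tends to zero, uniformly in $\xi$. Apply this at $\xi$ and at $0$, and divide. For any deterministic sequence $\xi=\xi_N$,
$$\frac1N\sum_je^{\mathrm i\xi x_j(s)}=e^{K(\xi)}\sum_jp_j(\delta)e^{\mathrm i\xi x_j(\delta)}+o_P(1),\tag{18}$$
where $K(\xi)=\int_0^{s-\delta}\big(\psi(\alpha+\mathrm i\xi)-\psi(\alpha)\big)d\alpha$. Because $\Lambda$ has bounded support,
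$$K(\xi)=\mathrm i\xi\,\psi(s-\delta)-\tfrac12\xi^2\big(\psi'(s-\delta)-\psi'(0)\big)\big(1+O(|\xi|)\big).$$
Moreover $\psi'(s-\delta)-\psi'(0)\sim v$, since $\psi'(T)-\psi'(T-3\delta)\le\ell^{0.99+o(1)}$.

Let $\nu_N$ be the empirical law of $(x_j(s)-m(s))/\sqrt v$. Let $\omega_N$ be the probability measure with mass $p_j(\delta)$ at $(x_j(\delta)+\psi(s-\delta)-m(s))/\sqrt v$. By (18), their characteristic functions satisfy, for each fixed $\xi$,
$$\hat\nu_N(\xi)=e^{-\xi^2/2}\,\hat\omega_N(\xi)+o_P(1).\tag{19}$$
The error is bounded, so it also tends to zero in $L^1$.

**Step 5: the Gaussian factor uses all the variance.** By (3), $E_\pi V/v\to1$. Hence $E\operatorname{Re}\hat\nu_N(\xi)\ge1-\xi^2/2-o(1)$. By (19),
$$\beta(\xi):=\limsup_{N\to\infty}E\big[1-\operatorname{Re}\hat\omega_N(\xi)\big]\le1-e^{\xi^2/2}(1-\xi^2/2),$$
which is $O(\xi^4)$ as $\xi\to0$. The inequality $1-\cos nz\le n^2(1-\cos z)$ gives $\beta(\xi)\le n^2\beta(\xi/n)$ for every $n\ge1$. Letting $n\to\infty$ shows that $\beta\equiv0$.

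Thus $\hat\omega_N(\xi)\to1$ and $\hat\nu_N(\xi)\to e^{-\xi^2/2}$ in probability, for every $\xi$. By the continuity theorem, $\nu_N\to\mathcal N(0,1)$ weakly in probability. The centred state at time $s$ has law $\pi$, so Theorem 4 follows. ∎
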